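\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\pd}{\partial}
\newcommand{\lsm}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle#1\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

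\begin{document}
\title[Gravity water waves without decay]{Scattering for the 3D gravity water waves without spatial decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three dimensional gravity water waves of infinite depth. For all data that are small in a Sobolev space of high order, we prove global existence and scattering. No weight and no symmetry is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the initial value problem for the gravity water wave system
\begin{equation}\label{ww}
\begin{aligned}
\pd_th&=G(h)\psi,\qquad (t,x)\in\R\times\R^2,\\
\pd_t\psi&=-h-\frac12|\nabla\psi|^2+\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)}.
\end{aligned}
\end{equation}
An incompressible irrotational fluid fills the region $\{y<h(t,x)\}\subset\R^3$, and $\psi$ is the trace of its velocity potential on the free surface. The Dirichlet--Neumann operator is $G(h)\psi=(\Phi_y-\nabla h\cdot\nabla\Phi)|_{y=h}$, where $\Phi$ is the harmonic extension of $\psi$ with finite Dirichlet integral. With $\La=|D|^{1/2}$ and $U=h+i\La\psi$, the system becomes a quasilinear dispersive equation
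\begin{equation}\label{main}
(\pd_t+i\La)U=\NN(U),\qquad U(0)=U_0,
\end{equation}
whose nonlinearity starts with quadratic terms.

Let us recall what is known for localized data. Local well-posedness in Sobolev spaces is due to Wu \cite{Wu99}; see also \cite{La05,La13,ABZ}. Global solutions of \eqref{ww} were constructed by Germain, Masmoudi and Shatah \cite{GMS} and by Wu \cite{Wu11}. For one dimensional surfaces see \cite{IP,AD,IT16}, and for gravity-capillary waves see \cite{DIPP}. These global results require the data to be small in weighted norms, from which a rate of decay in time is derived.

Less is known when the data are small only in $H^s$. Zheng \cite{Zh} combined Strichartz estimates with a quartic energy inequality. He proved that such solutions of \eqref{ww} are almost global, and that they are global if one adds a weight $|x|^\alpha$ with any $\alpha>0$. Hou and Yin \cite{HY} obtained the analogous statements for quasilinear Klein-Gordon equations in 2D. The case $\alpha=0$ was left open. The energy inequality has the form $E'\lsm\norm{U}_{W^{k,\infty}}^2E$, so it asks for a bound in $L^2_tL^\infty_x$. This is the forbidden endpoint of the 2D Strichartz estimates (compare \cite{MS}), and the available bound diverges logarithmically in time. Ifrim and Tataru have conjectured that cubic dispersive flows in two and higher dimensions nevertheless scatter for small non-localized data, and proved this for quasilinear Schr\"odinger flows \cite{IT24}.

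A related work is the treatment of the quadratic Klein-Gordon equation in the unweighted energy space by Guo and Shen \cite{GS}, which builds on \cite{Sh,GN}. They remove the quadratic terms by a normal form and then work only with Strichartz norms. In their perturbed Strichartz estimates, the nonlinear terms are measured in norms that interpolate between a Strichartz norm and a norm that is uniform in time. We follow them in combining a normal form with Strichartz estimates, here for the quasilinear equation \eqref{main}. We also use interpolation twice: once to absorb the derivatives lost in the normal form, and once to avoid the endpoint. We obtain the following.

\begin{thm}\label{thm}
Let $s\ge10^4$ be an integer. There exists $\ep_0>0$ such that if
\[
\norm{U_0}_{H^s(\R^2)}\le\ep\le\ep_0,
\]
then \eqref{main} has a unique global solution $U\in C(\R;H^{s-2})$, and
\[
\norm{U}_{L^\infty_tH^{s-2}_x}+\norm{U}_{L^4_{t,x}}\lsm\ep .
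\]
Moreover, there exist $U_\pm\in H^{s-2}$ such that
\[
\norm{U(t)-e^{-it\La}U_\pm}_{H^{s-2}}\to0,\qquad t\to\pm\infty .
\]
\end{thm}

\begin{rem}
\quad

(a) The theorem removes the weight from the global results of \cite{GMS,Wu11,Zh}. To our knowledge, it is the first global result for \eqref{ww} with general small Sobolev data. We have not tried to lower $s$, and we do not claim a uniform bound at the regularity of the data.

(b) The new step is the following. At frequency $N$, we bound the quartic terms in the energy by $\norm{U}_{L^r}^2\norm{P_NU}_{L^q}^2$, where $1/q+1/r=1/2$. The Strichartz constant for $L^q_tL^r_x$ is $O(\sqrt r)$, and $L^q_x$ interpolates between the energy and the Strichartz space $L^4_x$. With $r=\log N$, the energy at frequency $N$ grows by at most a factor $N^{C\ep^2}$, \emph{uniformly in time}. Thus the growth in time is traded for a small loss of regularity. The choice of $r$ is modelled on the uniqueness proof of Yudovich \cite{Yu}, and the conclusion resembles the losing estimates of \cite{BC}.

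(c) The good unknown and the symmetrization in Section \ref{s3} come from \cite{La05,AM,ABZ}, and cubic corrections of the energy from \cite{AD,HITW}. We redo these steps because we need the error terms in $L^r\times L^q$, with constants independent of $r$.
\end{rem}

\medskip
\noindent{\bf Notations}

$\bullet$ Implicit constants may depend on $s$, but never on $\ep$, on the time interval, on frequencies, or on the exponent $r$.

$\bullet$ $\norm{f}_p$ is the $L^p(\R^2)$ norm, $\jb{f,g}=\int f\bar g\,dx$, $f^+=f$ and $f^-=\bar f$.

$\bullet$ $P_\mu$, $\mu\in2^{\mathbb Z}$, are Littlewood-Paley projections with real radial symbols. $P_{\le\kappa}$ is a smooth cut-off to $|\xi|\le2\kappa$ that equals $1$ on $|\xi|\le\kappa$, and $P_{>\kappa}=1-P_{\le\kappa}$.

$\bullet$ $\BB^k_p$ is the Besov type space with norm $\norm{f}_{k,p}=\sum_\mu\jb{\mu}^k\norm{P_\mu f}_p$. It embeds in $W^{k,p}$. A multiplier that is homogeneous of degree $d\ge0$ and smooth away from $0$ maps $\BB^{k+d}_p$ to $\BB^k_p$, uniformly in $p\in[1,\infty]$. By Bernstein's inequality,
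\begin{equation}\label{bern}
\norm{f}_{k,p}\lsm\norm{f}_{H^{k+2}}\quad(p\ge3),\qquad
\norm{f}_{k,p_2}\lsm\norm{f}_{k+2,p_1}\quad(p_1\le p_2).
\end{equation}

$\bullet$ A pair $(q,r)$ is admissible if $1/q+1/r=1/2$ and $4\le r<\infty$.

\section{Normal form and perturbed Strichartz estimates}

We begin with two preliminary facts. The first is a weak form of the local theory.

\begin{prop}[\cite{Wu99}; see also {\cite[Chapter 4]{La13}}]\label{lwp}
For every $\delta>0$ there is $\delta'>0$ such that data with $\norm{U(t_0)}_{H^{s-2}}\le\delta'$ generate a solution of \eqref{main} in $C([t_0-1,t_0+1];H^{s-10})$ with norm at most $\delta$. Solutions in this class are unique.
\end{prop}

The second is the Strichartz estimate, with the size of its constant.

\begin{lem}\label{str}
For admissible $(q,r)$,
\[
\norm{e^{-it\La}P_\mu f}_{L^q_tL^r_x}\lsm\sqrt r\,\mu^{3/(2q)}\norm{P_\mu f}_2 .
\]
\end{lem}
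\begin{proof}
By scaling we take $\mu=1$. The Hessian of $|\xi|^{1/2}$ is nondegenerate, so at frequency one $e^{-it\La}$ maps $L^1$ to $L^\infty$ with norm $O(|t|^{-1})$. Hence it maps $L^{r'}$ to $L^r$ with norm $O(|t|^{-2/q})$. Convolution with $|t|^{-2/q}$ maps $L^{q'}(\R)$ to $L^q(\R)$ with norm $O((1-2/q)^{-1})=O(r)$, by \cite[Theorem 4.3]{LL}. The $TT^*$ argument completes the proof.
\end{proof}

\subsection{Expansion of the nonlinearity}
We flatten the fluid domain by $y=z+h(x)$, $z<0$, and write $\bar\nabla=(\nabla_x,\pd_z)$. The Laplacian becomes
\[
\mathcal L=\bar\nabla\cdot(I+Q)\bar\nabla,\qquad
Q=\begin{pmatrix}0&-\nabla h\\-\nabla h^T&|\nabla h|^2\end{pmatrix}.
\]
Let $\EE\psi=\bar\nabla e^{z|D|}\psi$. Let $\Pi$ be the orthogonal projection in $L^2(\{z<0\})$ onto the gradients of functions vanishing at $z=0$. Then $\Pi\EE=0$ and $\EE^*\EE=|D|$. The solution of $\mathcal L\Psi=0$, $\Psi|_{z=0}=\psi$, satisfies $\Pi(I+Q)\bar\nabla\Psi=0$. Therefore, if $\norm{\nabla h}_\infty$ is small,
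\begin{equation}\label{dn}
\bar\nabla\Psi=(1+\Pi Q)^{-1}\EE\psi,\qquad G(h)=|D|+\EE^*Q(1+\Pi Q)^{-1}\EE .
\end{equation}
The term of $G(h)$ that is linear in $h$ is $G_1(h)=-|D|h|D|-\dive h\nabla$. Put
\[
B=\frac{G(h)\psi+\nabla h\cdot\nabla\psi}{1+|\nabla h|^2},\qquad V=\nabla\psi-B\nabla h .
\]
Then
\[
\NN(U)=(G(h)-|D|)\psi+\frac i2\La\big((1+|\nabla h|^2)B^2-|\nabla\psi|^2\big).
\]
Expanding \eqref{dn} and $(1+|\nabla h|^2)^{-1}$, we write $\NN=\sum_{n\ge2}\NN_n(U,\dots,U)$, and similarly $B=\sum_{n\ge1}B_n$ and $V=\sum_{n\ge1}V_n$. The terms are symmetric, real multilinear and translation invariant.

\begin{lem}[Multilinear terms]\label{multi}
Let $0\le k\le s$ be an integer, $m\in\{2,3\}$, $p\in\{4,6\}$ and $n\ge m$. If $T_n$ is one of $\NN_n,B_n,V_n$, then
\[
\norm{T_n(f_1,\dots,f_n)}_{W^{k,p/m}}\le C^n\prod_{j\le m}\norm{f_j}_{k+4,p}\prod_{j>m}\norm{f_j}_{H^{k+6}} .
\]
For $\NN_n$, the norm on the left can be replaced by $\norm{\cdot}_{k,p/m}$. The bounds hold for each term of the expansions before symmetrization, with any $m$ of its arguments in the role of $f_1,\dots,f_m$.
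\end{lem}
\begin{proof}
After reflection in $z=0$, $\Pi$ is a matrix of double Riesz transforms. Hence it is bounded on $L^2_zW^{k,p}_x$ for $1<p<\infty$, see \cite{BCP}. Since $e^{z|D|}P_\mu$ has norm $O(e^{cz\mu})$ on every $L^p$,
\[
\norm{\EE\psi}_{L^2_zW^{k,p}}\lsm\norm{\La\psi}_{k,p},\qquad
\norm{\EE^*F}_{k,p}\lsm\norm{F}_{L^2_zW^{k+1,p}} .
\]
A term of degree $n$ is a sum of at most $C^n$ products, followed by $\La$ in the case of $\im\NN$. The factors are $\nabla h$, $\nabla\psi$, $|D|\psi$, and chains $\EE^*Q\Pi Q\cdots\Pi Q\EE\psi$.

Call $f_1,\dots,f_m$ the marked arguments, and consider a chain that contains $i$ of them. We place marked factors $\nabla h$ in $W^{k+3,p}$ and unmarked ones in $W^{k+3,\infty}$. We place $\EE\psi$ in $L^2_zW^{k+3,p}$ if it is marked, and in $L^2_zW^{k+3,20}$ if it is not. Then $\Pi$ is only used with reciprocal exponents in $[1/20,4/5]$. By H\"older's and Bernstein's inequalities, the chain is bounded in $\BB^{k+1}_{p/i}$, with $p/0=\infty$. It remains to multiply the factors in $W^{k+1,\cdot}$, and to use \eqref{bern} for the unmarked arguments. The stronger bound for $\NN_n$ follows because $\re\NN_n$ is a sum of chains and $\norm{\La f}_{k,p}\lsm\norm{f}_{W^{k+1,p}}$.
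\end{proof}

\subsection{Normal form}

\begin{lem}[Boundary term]\label{nf}
There is a symmetric real bilinear operator $\Om$ such that
\begin{equation}\label{nfid}
(\pd_t+i\La)\Om(f,g)=\NN_2(f,g)+\Om((\pd_t+i\La)f,g)+\Om(f,(\pd_t+i\La)g).
\end{equation}
Uniformly for exponents in $[1,\infty]$ with $1/p=1/p_1+1/p_2$,
\[
\norm{\Om(f,g)}_{k,p}+\norm{\NN_2(f,g)}_{k,p}\lsm\norm{f}_{k+2,p_1}\norm{g}_{k+2,p_2}.
\]
\end{lem}
\begin{proof}
Let $\xi=\xi_1+\xi_2$. The operator $\NN_2$ is a linear combination of multipliers acting on $(f^{\iota_1},g^{\iota_2})$, $\iota_j=\pm$. Up to exchanging $\xi_1$ and $\xi_2$, their symbols are
\begin{align*}
n'&=\frac{\xi\cdot\xi_2-|\xi||\xi_2|}{|\xi_2|^{1/2}}=\frac{(|\xi|-|\xi_2|)^2-|\xi_1|^2}{2|\xi_2|^{1/2}},\\
n''&=|\xi|^{1/2}\frac{\xi_1\cdot\xi_2+|\xi_1||\xi_2|}{|\xi_1|^{1/2}|\xi_2|^{1/2}}
=|\xi|^{1/2}\frac{|\xi|^2-(|\xi_1|-|\xi_2|)^2}{2|\xi_1|^{1/2}|\xi_2|^{1/2}} .
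\end{align*}
We define $\Om$ by dividing each symbol by $i\Theta$, where $\Theta=|\xi|^{1/2}-\iota_1|\xi_1|^{1/2}-\iota_2|\xi_2|^{1/2}$. This gives \eqref{nfid}.

Localize to $|\xi|\sim\mu_0$ and $|\xi_j|\sim\mu_j$. As independent variables take the smallest of the three frequencies and one of the others. Say that a symbol has size $M$ if it is $O(M)$ and each derivative gains the inverse of the corresponding frequency. Such a symbol has a kernel of $L^1$ norm $O(M)$.

Both $n'$ and $n''$ have size $(\mu_0\mu_{\min}\mu_{\max})^{1/2}$. To see this, use the second formula for $n'$ when $\mu_1=\mu_{\min}$, the second formula for $n''$ when $\mu_0=\mu_{\min}$, and the first formulas otherwise. If $0<x\le y\le z\le x+y$, then $\sqrt x+\sqrt y-\sqrt z\ge(2-\sqrt2)\sqrt x$. Thus $|\Theta|\gtrsim\mu_{\min}^{1/2}$. When $\mu_{\min}\ll\mu_{\max}$, $\Theta$ has size $\mu_{\min}^{1/2}$ if its two large terms have opposite signs, and $|\Theta|\sim\mu_{\max}^{1/2}$ otherwise. In all cases $1/\Theta$ has size $\mu_{\min}^{-1/2}$, so the symbol of $\Om$ has size $(\mu_0\mu_{\max})^{1/2}$. Summation over $\mu_0\lsm\max(\mu_1,\mu_2)$, and then over $\mu_1,\mu_2$, gives the estimate.
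\end{proof}

After the normal form reduction, \eqref{main} reads
\begin{equation}\label{red}
(\pd_t+i\La)\big(U-\Om(U,U)\big)=\mathcal C:=\sum_{n\ge3}\NN_n(U,\dots,U)-2\Om(\NN(U),U).
\end{equation}
The estimates above lead to the following perturbed Strichartz estimate. From now on $\rho=s-100$.

\begin{prop}\label{pert}
There is $\delta>0$ with the following property. Let $U\in C([0,T];H^{s-10})$ solve \eqref{main}, with $\norm{U}_{L^\infty H^{s-10}}\le\delta$ and $\norm{U_0}_{H^s}\le\ep$. If $\ep$ is small enough, then on $[0,T]$, for all admissible $(q,r)$,
\[
\norm{U}_{L^\infty H^\rho}+\norm{\mathcal C}_{L^1H^\rho}\lsm\ep,\qquad
\norm{U}_{L^q\BB^{\rho-2}_r}\lsm\sqrt r\,\ep .
\]
\end{prop}
\begin{proof}
Let
\[
X=\norm{U_0}_{H^\rho}+\norm{\Om(U,U)}_{L^2H^\rho\cap L^\infty H^\rho}+\norm{\mathcal C}_{L^1H^\rho}.
\]
Apply Lemma \ref{str} and Minkowski's inequality to \eqref{red}, and Bernstein's inequality to $\Om(U,U)$. We get $\norm{U}_{L^\infty H^\rho}\lsm X$ and
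\begin{equation}\label{dy}
\norm{P_\mu U}_{L^qL^r}\lsm\sqrt r\min(\mu^{3/8},\mu^{1-\rho})X .
\end{equation}
So it suffices to show $X\lsm\ep$. Interpolate the case $(q,r)=(5/2,10)$ of \eqref{dy} with the bound in $L^\infty H^{\rho+90}$. This gives
\[
\norm{U}_{L^3\BB^{\rho+10}_6}\lsm X^{5/6},\qquad \norm{U}_{L^4\BB^{\rho+10}_4}\lsm X^{5/8}.
\]
Also $\norm{U}_{L^\infty H^{\rho+4}}\lsm X^{3/4}$ if $X\le1$. For small $\delta$ the series converge, and Lemmas \ref{multi} and \ref{nf} yield
\[
\norm{\mathcal C}_{H^\rho}\lsm\norm{U}_{\rho+6,6}^3,\qquad
\norm{\Om(U,U)}_{H^\rho}\lsm\norm{U}_{\rho+2,4}^2\lsm\norm{U}_{H^{\rho+4}}^2 .
\]
Hence $X\lsm\ep+X^{5/4}$ as long as $X\le1$. Since $X$ depends continuously on $T$ and is $O(\ep)$ at $T=0$, we conclude that $X\lsm\ep$.
\end{proof}

\section{High frequency analysis and modified energy estimate}\label{s3}

In this section $U$ is as in Proposition \ref{pert}. We fix a large dyadic number $N$ and put
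\[
r=\log N,\qquad \frac1q=\frac12-\frac1r,\qquad \kappa=N^{3/4},\qquad
U_\lo=P_{\le\kappa}U,\qquad U_\hi=P_{>\kappa}U .
\]
Note that $1/q'=1/q+2/r$. The solution is measured by
\[
\beta(t)=\norm{U}_{\rho-2,4},\qquad b(t)=\norm{U}_{40,r}+\norm{U}_{40,6}^{3/2}.
\]
Since $\norm{U}_{40,6}^{3/2}\in L^2_t\cap L^\infty_t$, Proposition \ref{pert} gives
\begin{equation}\label{bb}
b+\beta\lsm\ep,\qquad \norm{\beta}_{L^4_t}\lsm\ep,\qquad \norm{b}_{L^q_t}\lsm\sqrt r\,\ep .
\end{equation}
We also fix a dyadic $\nu\in[N^{7/8},N^{9/8}]$. A \emph{cut-off} is a function $\phi=\phi_0(\xi/\nu)$, where $\phi_0\in C_0^\infty(\R^2\setminus\{0\})$ is real and radial. Only finitely many $\phi_0$ are used. We write $\phi\prec\chi$ if $\chi_0=1$ near the support of $\phi_0$.

\subsection{The linearized system}
From now on $G$, $B$ and $V$ are evaluated at $U_\lo=h_\lo+i\La\psi_\lo$. Set
\[
a=1+\pd_tB+V\cdot\nabla B,\qquad \mathbf c=(\nabla h_\lo,B,V,a-1).
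\]

\begin{lem}[Coefficients]\label{coef}
Let $c$ be a component of $\mathbf c$ or $\pd_t\mathbf c$. Then $c=c^{(1)}+c^{(2)}$, where $c^{(1)}=\sum_\pm m_\pm(D)U_\lo^\pm$. The multipliers $m_\pm$ are smooth away from $0$ and homogeneous of degree between $1/2$ and $3/2$. Moreover
\begin{gather*}
\norm{c}_{W^{5,\infty}}\lsm\ep,\quad \norm{c}_{W^{5,4}}\lsm\beta,\quad
\norm{c}_{W^{5,r}}\lsm b,\quad \norm{c^{(2)}}_{W^{5,r/2}}\lsm b^2,\\
\norm{P_{>N^{5/6}}c}_{L^2\cap L^\infty}\lsm N^{-10s}\beta^2 .
\end{gather*}
\end{lem}
\begin{proof}
We have $\pd_tU=-i\La U+\NN(U)$ and $\pd_t^2U=-i\La\pd_tU+\NN'(U)\pd_tU$. For $j\le2$ and $p\in\{4,6\}$, Lemma \ref{multi} and \eqref{bern} give $\norm{\pd_t^jU}_{H^{14}}\lsm\ep$ and $\norm{\pd_t^jU}_{14,p}\lsm\norm{U}_{40,p}$. Next,
\begin{equation}\label{dt}
\norm{\pd_t^jU-(-i\La)^jU}_{14,r/2}\lsm b^2 .
\end{equation}
Indeed, quadratic terms are estimated by Lemma \ref{nf} with $p_1=p_2=r$. Terms of higher degree are $O(\norm{U}_{40,6}^3)$ in an $L^2$ Sobolev space, and \eqref{bern} applies.

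Each $c$ is a power series in $\pd_t^jU_\lo$, $j\le2$. Its linear term is built from $\nabla h_\lo$, $B_1=|D|\psi_\lo$ and $V_1=\nabla\psi_\lo$. We obtain $c^{(1)}$ from it by replacing $\pd_t$ with $-i\La$, and \eqref{dt} bounds the error. The quadratic terms
\[
B_2=G_1(h)\psi+\nabla h\cdot\nabla\psi,\qquad V_2=-(|D|\psi)\nabla h
\]
and their time derivatives are $O(b^2)$ in $W^{6,r/2}$ by H\"older's inequality, because $|D|$ maps $W^{k+2,p}$ to $W^{k,p}$ uniformly in $p$. By Lemma \ref{multi}, the terms of higher degree in $B$, $V$ and their time derivatives are $O(\norm{U}_{40,6}^3)$ in $H^8\subset W^{6,r/2}$. All the nonlinear terms are also $O(\beta^2)$ in $H^8$. These facts, together with H\"older's inequality for $V\cdot\nabla B$, give the first four bounds.

Finally, a term of degree $n$ has frequency at most $2n\kappa$. Only degrees $n\gtrsim N^{1/12}$ contribute to $P_{>N^{5/6}}c$, and they are $O(C^n\ep^{n-2}\beta^2)$ in $H^2$.
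\end{proof}

Write $U_\hi=\eta+i\La\psi_\hi$ and define
\[
\omega=\psi_\hi-B\eta,\qquad Y=\eta+i\La\omega=U_\hi-i\La(B\eta),\qquad
A_p=\sum_{\nu'\sim\nu}\norm{P_{\nu'}Y}_p .
\]
The sum runs over a fixed number of neighbouring dyadic blocks, enough to cover all our cut-offs. We call a function \emph{negligible} if its $L^{4/3}$ norm is $O(N^{-4s/3}\beta^3)$.

If $\phi\prec\chi$, only $P_{>N^{5/6}}c$ contributes to $\phi(D)\big(c\,(1-\chi(D))f\big)$. Hence
\begin{equation}\label{tail}
\begin{aligned}
\norm{\phi(D)\big(c\,(1-\chi(D))f\big)}_{4/3}&\lsm N^{-10s}\beta^2\norm{f}_4,\\
\norm{\phi(D)\big(c\,(1-\chi(D))f\big)}_{p}&\lsm N^{-10s}\beta^2\norm{f}_p .
\end{aligned}
\end{equation}
In the same way $\phi(D)G(1-\chi(D))\omega$ is negligible. Here only the terms of degree $n\gtrsim N^{1/8}$ contribute, and we apply Lemma \ref{multi} with $(m,p)=(3,4)$.

By the definition of $\beta$ we have $\norm{U_\hi}_{4,4}\lsm N^{-\frac34(s-106)}\beta$ and $\norm{\phi(D)U}_4\lsm N^{-\frac78(s-102)}\beta$. With Lemma \ref{nf} and \eqref{tail}, this gives
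\begin{equation}\label{small}
\norm{\NN_2(U_\hi,U_\hi)}_2+\norm{\Om(U_\hi,U_\hi)}_2\lsm N^{-4s/3}\beta^2,\qquad
A_4\lsm N^{-3s/4}\beta .
\end{equation}
Since $s\ge10^4$, these bounds and all our bounds on negligible terms hold with a spare factor $N^{-100}$. Thus a few extra derivatives at frequency $\nu$ are harmless.

\begin{lem}\label{lin}
We have
\begin{equation}\label{sys}
\begin{aligned}
\pd_t\eta&=G\omega-\dive(V\eta)+F_1,\\
\pd_t\omega&=-V\cdot\nabla\omega-a\eta+F_2-BF_1,
\end{aligned}
\end{equation}
with real $F_1,F_2$. For every cut-off $\phi$, the functions $\phi(D)(BF_1)$ and
\[
\phi(D)\big(F_1+i\La F_2-\NN_2(U_\hi,U_\hi)\big)
\]
are negligible.
\end{lem}
\begin{proof}
Put $F_1+i\La F_2=P_{>\kappa}\NN(U)-\NN'(U_\lo)U_\hi$. Then $U_\hi$ solves the linearization of \eqref{main} at $U_\lo$ with this source. The shape derivative formula \cite{La05,La13} says that the variation of $G(h)\psi$ in the direction $(\eta,\psi_\hi)$ is $G\omega-\dive(V\eta)$. This is the first equation. The variation of the right side of the second equation of \eqref{ww} is
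\[
-\eta-V\cdot\nabla\psi_\hi+BV\cdot\nabla\eta+B\big(G\omega-\dive(V\eta)\big).
\]
Subtracting $\pd_t(B\eta)$ gives the second equation of \eqref{sys}.

Next, expand $\NN(U_\lo+U_\hi)-\NN'(U_\lo)U_\hi$ in powers of $U_\hi$. The term $\phi(D)\NN(U_\lo)$ is negligible, since only degrees $n\gtrsim N^{1/8}$ contribute. There is no term linear in $U_\hi$. Apart from $\NN_2(U_\hi,U_\hi)$, the other terms have degree at least three and contain $U_\hi$ at least twice. They are negligible by Lemma \ref{multi} with $(m,p)=(3,4)$. The claim on $BF_1$ now follows from \eqref{tail}, \eqref{small} and $\norm{B}_4+\norm{F_1}_4\lsm\beta$.
\end{proof}

\subsection{Symbolic calculus}
All symbols $\sigma(x,\xi)$ below are supported in $|\xi|\sim\nu$. Put
\[
\Op(\sigma)f=\frac1{(2\pi)^2}\int e^{ix\cdot\xi}\sigma(x,\xi)\hat f(\xi)\,d\xi,\qquad
[\sigma]_p=\max_{|\alpha|\le4}\sup_\xi\nu^{|\alpha|}\norm{\pd_\xi^\alpha\sigma(\cdot,\xi)}_p .
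\]
Then $\Op(\sigma)f(x)=\int K(x,y)f(x-y)\,dy$, with $\norm{K(\cdot,y)}_p\lsm[\sigma]_p\,\nu^2\jb{\nu y}^{-4}$. The kernels of $\Op(\sigma)^*$ and $\Op(\bar\sigma)$ are $\bar K(x-y,-y)$ and $\bar K(x,-y)$. The operator $\mathcal D(\sigma,\sigma')=\Op(\sigma)\Op(\sigma')-\Op(\sigma\sigma')$ is given by
\[
\mathcal D(\sigma,\sigma')f(x)=\iint K(x,y)\big(K'(x-y,y')-K'(x,y')\big)f(x-y-y')\,dy\,dy' .
\]
So, uniformly for exponents related by H\"older's inequality,
\begin{equation}\label{ker}
\begin{aligned}
\norm{\Op(\sigma)f}_p+\norm{\Op(\sigma)^*f}_p&\lsm[\sigma]_{p_1}\norm{f}_{p_2},\\
\norm{(\Op(\sigma)^*-\Op(\bar\sigma))f}_p&\lsm\nu^{-1}[\nabla_x\sigma]_{p_1}\norm{f}_{p_2},\\
\norm{\mathcal D(\sigma,\sigma')f}_p&\lsm\nu^{-1}[\sigma]_{p_1}[\nabla_x\sigma']_{p_2}\norm{f}_{p_3}.
\end{aligned}
\end{equation}

A \emph{linear symbol of order $m$} is $\sigma(x,\xi)=\sum_\pm\ell_\pm(D_x,\xi)U^\pm_\lo(x)$, where $\ell_\pm(\zeta,\xi)$ is independent of time and, for $|\zeta|\le4\kappa$,
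\begin{equation}\label{ls}
|\pd_\zeta^\alpha\pd_\xi^{\alpha'}\ell_\pm|\lsm\nu^{m-|\alpha'|}|\zeta|^{1/2-|\alpha|}\jb{\zeta}^3 .
\end{equation}
A dyadic decomposition in $\zeta$ shows that
\begin{equation}\label{lsb}
[\sigma]_p+[\nabla_x\sigma]_p\lsm\nu^m\norm{U}_{5,p}.
\end{equation}
This remains true if the factor $|\zeta|^{1/2}$ is dropped from \eqref{ls}.

Let $\OO^m$ be the class of operators $\Op(\sigma)+R$, where $\sigma$ is a linear symbol of order $m$ and
\begin{equation}\label{rem}
\norm{Rf}_{q'}\lsm\nu^mb^2\norm{f}_q .
\end{equation}
Let $\Sigma^m$ be the class of symbols $\sigma=\nu^mH(\mathbf c(t,x),\xi/\nu)$, where $H$ is smooth near $\mathbf c=0$, with bounds independent of $\nu$. For these we write $\sigma_0=\nu^mH(0,\xi/\nu)$.

\begin{lem}\label{calc}
Let $\sigma\in\Sigma^m$ and $\sigma'\in\Sigma^{m'}$. Then
\begin{gather*}
\Op(\sigma-\sigma_0),\ \Op(\pd_t\sigma)\in\OO^m,\qquad
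\Op(\sigma)\OO^{m'},\ \OO^{m'}\Op(\sigma)\subset\OO^{m+m'},\\
\Op(\sigma)^*-\Op(\bar\sigma)\in\OO^{m-1},\qquad \mathcal D(\sigma,\sigma')\in\OO^{m+m'-1}.
\end{gather*}
\end{lem}
\begin{proof}
By Taylor's formula and Lemma \ref{coef}, $\sigma=\sigma_0+\sigma_1+\sigma_2$, where $\sigma_1$ is a linear symbol of order $m$. Moreover
\[
[\sigma_2]_{r/2}+[\nabla_x\sigma_2]_{r/2}\lsm\nu^mb^2,\qquad
[\sigma-\sigma_0]_r+[\nabla_x\sigma]_r\lsm\nu^mb .
\]
There is a similar decomposition of $\pd_t\sigma$, without the first term. With \eqref{ker}, this proves the first claim. For the second, note that composition with $\sigma_0(D)$ preserves linear symbols, that $\Op(\sigma)$ is bounded on every $L^p$, and that a product of two operators with symbols of size $b$ in $L^r$ satisfies \eqref{rem}.

Next, $\mathcal D(\sigma,\sigma_0')=0$. The operator $\mathcal D(\sigma_0,\sigma_1')$ has the linear symbol given by $(\sigma_0(\xi+\zeta)-\sigma_0(\xi))\ell'_\pm(\zeta,\xi)$, which gains $|\zeta|/\nu$. The remaining pieces $\mathcal D(\sigma_0,\sigma'_2)$ and $\mathcal D(\sigma-\sigma_0,\sigma'-\sigma'_0)$ satisfy \eqref{rem} with order $m+m'-1$, by \eqref{ker}. The adjoint is treated in the same way.
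\end{proof}

Let $\lambda=\big((1+|\nabla h_\lo|^2)|\xi|^2-(\nabla h_\lo\cdot\xi)^2\big)^{1/2}$.

\begin{lem}[Dirichlet--Neumann term]\label{dnl}
If $\phi\prec\chi$, then $\phi(D)G\chi(D)-\Op(\phi\lambda)\in\OO^0$.
\end{lem}
\begin{proof}
Write $h=h_\lo$. The function $\alpha=(\lambda+i\nabla h\cdot\xi)/(1+|\nabla h|^2)$ solves
\[
(1+|\nabla h|^2)\alpha^2-2i(\nabla h\cdot\xi)\alpha-|\xi|^2=0 .
\]
Let $\Phi=\Op(e^{z\alpha}\chi)f$. At $z=0$ its trace is $\chi(D)f$, and its conormal derivative $(1+|\nabla h|^2)\Phi_z-\nabla h\cdot\nabla\Phi$ is $\Op(\lambda\chi)f$. Moreover $\mathcal L\Phi=\Op(e_z)f$, with
\[
e_z=\big(\Delta_x+2i\xi\cdot\nabla_x-2\nabla h\cdot\nabla_x\pd_z-(\Delta h)\pd_z\big)e^{z\alpha}\chi .
\]
If $e_z^{(1)}$ denotes the part of $e_z$ that is linear in $h$, then
\[
[e_z]_r\lsm\nu e^{cz\nu}b,\qquad [e_z-e_z^{(1)}]_{r/2}\lsm\nu e^{cz\nu}b^2 .
\]

Let $g$ have frequency $\sim\nu$, and let $\Psi=e^{z|D|}g+\Psi'$ solve $\mathcal L\Psi=0$, $\Psi|_{z=0}=g$. Green's formula gives
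\begin{equation}\label{green}
\jb{(\Op(\lambda\chi)-G\chi(D))f,g}=\int_{-\infty}^0\jb{\Op(e_z)f,\Psi(z)}\,dz .
\end{equation}
By \eqref{dn}, $\norm{\bar\nabla\Psi'}_{L^2_{x,z}}\lsm\norm{Q\EE g}_{L^2_{x,z}}\lsm\nu^{1/2}b\norm{g}_q$. As $\Psi'$ vanishes at $z=0$, we get $\norm{\Psi'(z)}_2\lsm|z\nu|^{1/2}b\norm{g}_q$. Thus, up to $O(b^2\norm{f}_q\norm{g}_q)$, the right side of \eqref{green} equals $\int\jb{\Op(e_z^{(1)})f,e^{z|D|}g}\,dz$.

This integral is the part of \eqref{green} that is linear in $h$. Since $\lambda-|\xi|$ is quadratic in $\nabla h$, it equals $-\jb{G_1(h)\chi(D)f,g}$. The multiplier of $G_1(h)$ is $\frac12((|\xi+\zeta|-|\xi|)^2-|\zeta|^2)$, so $\phi(D)G_1(h)\chi(D)$ has a linear symbol of order $0$. Finally, $\phi(D)\Op(\lambda\chi)-\Op(\phi\lambda)\in\OO^0$ by Lemma \ref{calc}.
\end{proof}

We can now symmetrize \eqref{sys}. For cut-offs $\phi\prec\chi$, put
\[
\gamma=\sqrt{\lambda/a},\qquad W_\phi=\phi(D)\eta+i\Op(\gamma\phi)\omega,\qquad
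\tau_\chi=\big(V\cdot\xi+\sqrt{a\lambda}\big)\chi .
\]
Since $\gamma=|\xi|^{1/2}$ when $\mathbf c=0$, \eqref{ker} gives
\begin{equation}\label{WY}
\norm{W_\phi}_p\lsm A_p,\qquad
\norm{W_\phi-\phi(D)Y}_2\lsm\min(\ep A_2,\ bA_q,\ \beta A_4).
\end{equation}
We write $f\approx g$ if
\[
f-g=\mathcal A_1\chi'(D)Y+\mathcal A_2\chi'(D)\bar Y+\text{negligible}
\]
for some cut-off $\chi'$ and some $\mathcal A_1,\mathcal A_2\in\OO^0$. In particular, $\mathcal A\chi'(D)\eta\approx0$ for $\mathcal A\in\OO^0$, and $\mathcal A\chi'(D)\omega\approx0$ for $\mathcal A\in\OO^{1/2}$.

\begin{lem}\label{sym}
We have $(\pd_t+i\Op(\tau_\chi))W_\phi\approx\phi(D)\NN_2(U_\hi,U_\hi)$.
\end{lem}
\begin{proof}
By \eqref{tail} and the remark after it, we may insert $\chi(D)$ in front of $\eta$ and $\omega$ on the right side of \eqref{sys}. Lemmas \ref{lin}, \ref{calc} and \ref{dnl} then give
\begin{align*}
\pd_t\phi(D)\eta&\approx\Op(\phi\lambda)\omega-i\Op(\phi V\cdot\xi)\eta+\phi(D)F_1,\\
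\pd_t\Op(\gamma\phi)\omega&\approx-i\Op(\gamma\phi V\cdot\xi)\omega-\Op(\gamma\phi a)\eta+\La\phi(D)F_2 .
\end{align*}
In the second line we used that $\Op((\gamma-|\xi|^{1/2})\phi)F_2$ is negligible, by \eqref{small} and $\norm{\mathbf c}_4\lsm\beta$. Since $\gamma a=\sqrt{a\lambda}$ and $\gamma\sqrt{a\lambda}=\lambda$, Lemma \ref{calc} also gives
\[
i\Op(\tau_\chi)W_\phi\approx i\Op\big(\phi(V\cdot\xi+\gamma a)\big)\eta-\Op\big(\phi(\gamma V\cdot\xi+\lambda)\big)\omega .
\]
Add the first line, $i$ times the second, and the last one, and use Lemma \ref{lin}.
\end{proof}

\subsection{Modified energy estimate}

\begin{prop}\label{energy}
For $0\le t\le T$,
\[
\norm{P_\nu Y(t)}_2^2\lsm A_2(0)^2+\ep A_2(t)^2+\int_0^tb^2A_q^2\,dt'+\ep^2N^{-2s-1}.
\]
\end{prop}
\begin{proof}
Call a quantity \emph{acceptable} if it is $O(b^2A_q^2+N^{-2s-1}\beta^4)$. By \eqref{small}, the following are acceptable:
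\begin{itemize}
\item the pairing of two functions that are $O(bA_q+N^{-4s/3}\beta^2)$ in $L^2$;
\item the pairing of a function $O(b^2A_q)$ in $L^{q'}$ with a function $O(A_q)$ in $L^q$;
\item the pairing of a negligible function with a function $O(N^{-3s/4}\beta)$ in $L^4$.
\end{itemize}
Let $\phi$ be the symbol of $P_\nu$, and $W=W_\phi$.

\smallskip
\emph{Step 1: the cubic terms.} We differentiate $\norm{W}_2^2$ using Lemma \ref{sym}. As $\tau_\chi$ is real, $\Op(\tau_\chi)^*-\Op(\tau_\chi)\in\OO^0$. All remainders of type \eqref{rem} are acceptable. If $\sigma$ is a linear symbol of order $0$, then $\Op(\sigma)$ and its adjoint map $L^q$ to $L^2$ with norm $O(b)$. So \eqref{WY} allows us to exchange $W$ and $\phi(D)Y$ in the terms with linear symbols. In the term with $\NN_2$ we may replace $W$ by $\phi(D)U$, because $\norm{W-\phi(D)U}_2\lsm N^{-3s/4}\beta^2$ by \eqref{WY} and \eqref{tail}.

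Choose a cut-off $\chi'$ that equals $1$ on all input and output frequencies of the linear symbols that occur, and let $\wt W=W_{\chi'}$. Using \eqref{WY} once more, we obtain, up to acceptable terms,
\begin{equation}\label{cubic}
\begin{aligned}
\frac d{dt}\norm{W}_2^2={}&\re\jb{\Op(\sigma_1)\wt W,\wt W}+\re\int\Op(\sigma_2)\wt W\cdot\wt W\,dx\\
&+2\re\jb{\NN_2(U_\hi,U_\hi),\phi^2(D)U},
\end{aligned}
\end{equation}
where $\sigma_1,\sigma_2$ are linear symbols of order $0$.

\smallskip
\emph{Step 2: correction of the first two terms.} Let $\ell_{j,\pm}$ be the multipliers of $\sigma_j$, and
\[
\Theta_{1,\pm}=\pm|\zeta|^{1/2}+|\xi|^{1/2}-|\xi+\zeta|^{1/2},\qquad
\Theta_{2,\pm}=\pm|\zeta|^{1/2}+|\xi|^{1/2}+|\xi+\zeta|^{1/2}.
\]
Since $|\zeta|\ll\nu$, we have $|\Theta_{1,\pm}|\sim|\zeta|^{1/2}$ and $|\Theta_{2,\pm}|\sim\nu^{1/2}$, with the natural bounds for derivatives. Define symbols $\varsigma_j$ by the multipliers $i\ell_{j,\pm}/\Theta_{j,\pm}$, and put $S_j=\Op(\varsigma_j)$. By \eqref{lsb} and the sentence after it,
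\[
[\varsigma_1]_p+[\nabla_x\varsigma_1]_p+\nu^{1/2}\big([\varsigma_2]_p+[\nabla_x\varsigma_2]_p\big)\lsm\norm{U}_{5,p}.
\]
The correction
\[
E'=\re\jb{S_1\wt W,\wt W}+\re\int S_2\wt W\cdot\wt W\,dx
\]
is therefore $O(\ep A_2^2)$. To differentiate it, take $\chi''\succ\chi'$ and write $\tau_{\chi''}=|\xi|^{1/2}\chi''+\tau'$. Then $[\tau']_r+[\nabla_x\tau']_r\lsm\nu b$. There are four contributions.

(i) The linear flow $-i\La$, acting on $U_\lo$ and on $\wt W$, multiplies the multipliers by $-i\Theta_{j,\pm}$. This gives exactly the first two terms on the right of \eqref{cubic}.

(ii) The nonlinear part of $\pd_tU_\lo$ is $O(b^2)$ in $\BB^5_{r/2}$ by \eqref{dt}. Its contribution is acceptable.

(iii) The source in Lemma \ref{sym} for $\wt W$ is a sum of terms that are $O(bA_q+N^{-4s/3}\beta^2)$ in $L^2$, or $O(b^2A_q)$ in $L^{q'}$, or negligible. It is paired with $S_j\wt W$ or $S_j^*\wt W$, or with their analogues for the complex conjugate. These are $O(bA_q)$ in $L^2$ and $O(A_p)$ in $L^p$. So this contribution is acceptable.

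(iv) The term $-i\Op(\tau')\wt W$ produces the forms of the operators
\[
S_1\Op(\tau')-\Op(\tau')^*S_1,\qquad S_2\Op(\tau')+\Op(\tau')^tS_2,
\]
where ${}^t$ is the transpose. By \eqref{ker}, up to operators of norm $O(b^2)$ from $L^q$ to $L^{q'}$, their symbols are $\varsigma_1(\tau'-\tau')=0$ and
\[
\varsigma_2\big(\tau'(x,\xi)+\tau'(x,-\xi)\big)=2\varsigma_2\big(\sqrt{a\lambda}-|\xi|^{1/2}\big)\chi'' .
\]
The last symbol has $[\,\cdot\,]_{r/2}\lsm\nu^{-1/2}b\cdot\nu^{1/2}b$. Hence this contribution is also acceptable.

\smallskip
\emph{Step 3: correction of the last term.} Let $E''=2\re\jb{\Om(U_\hi,U_\hi),\phi^2(D)U}$. By \eqref{small}, $|E''|\lsm\ep^3N^{-2s-1}$. By \eqref{nfid}, the derivative of $E''$ is the last term of \eqref{cubic} plus
\[
4\re\jb{\Om(P_{>\kappa}\NN(U),U_\hi),\phi^2(D)U}+2\re\jb{\Om(U_\hi,U_\hi),\phi^2(D)\NN(U)} .
\]
Lemma \ref{multi} gives $\norm{\NN(U)}_{\rho-6,2}\lsm\beta^2$. Thus $\Om(P_{>\kappa}\NN(U),U_\hi)$ is negligible by Lemma \ref{nf}, and $\norm{\phi^2(D)\NN(U)}_2\lsm N^{-3s/4}\beta^2$. Both terms are acceptable.

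\smallskip
Altogether, $\frac d{dt}(\norm{W}_2^2-E'-E'')$ is acceptable. We integrate in time and use \eqref{bb} and \eqref{WY}.
\end{proof}

\section{Global existence and scattering}

\subsection{Uniform bound at high frequency}
Proposition \ref{pert} assumes a bound in $H^{s-10}$, but controls the solution only in $H^{s-100}$. We now recover the lost derivatives.

\begin{prop}\label{high}
Under the assumptions of Proposition \ref{pert}, and for $\ep$ small enough,
\[
\norm{U}_{L^\infty([0,T];H^{s-3/2})}\lsm\ep .
\]
\end{prop}
\begin{proof}
Fix a large dyadic $N$, and let $r,q,b,Y$ be as in Section \ref{s3}. Put
\[
m_\nu=\min(\nu/N,N/\nu)^{24s},\qquad y_p(t)=\sum_{\nu\ge1}m_\nu\norm{P_\nu Y(t)}_p^2 .
\]
We have $\norm{Y}_2\lsm\ep$ and $\norm{Y}_4\lsm\beta$. Hence $y_4\lsm\beta^2$, and the blocks outside $[N^{7/8},N^{9/8}]$ contribute $O(\ep^2N^{-3s})$ to $y_2$. For the other blocks, \eqref{tail} gives
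\[
\norm{P_\nu Y(0)}_2\lsm\ep\nu^{1/2-s}+\ep N^{-9s}.
\]
Thus $y_2(0)\lsm\ep^2N^{1-2s}$.

Multiply the inequality of Proposition \ref{energy} by $m_\nu$ and sum over $\nu\in[N^{7/8},N^{9/8}]$. Neighbouring weights are comparable, so the term $\ep A_2(t)^2$ can be absorbed. We get
\[
y_2(t)\le y_*+C\int_0^tb^2y_q\,dt'=:\mathsf y(t),\qquad y_*=C\ep^2N^{1-2s},
\]
with $C\ge1$. Let $\theta=4/r$, so that $1/q=(1-\theta)/2+\theta/4$. By H\"older's inequality,
\[
y_q\le y_2^{1-\theta}y_4^\theta\lsm\mathsf y^{1-\theta}\beta^{2\theta}.
\]
Therefore $(\mathsf y^\theta)'\lsm\theta\,b^2\beta^{2\theta}$. Since $2/q+\theta/2=1$, \eqref{bb} gives
\[
\mathsf y(t)^\theta\le y_*^\theta+\frac Cr\norm{b}_{L^q_t}^2\norm{\beta}_{L^4_t}^{2\theta}
\le y_*^\theta+C\ep^2\ep^{2\theta}.
\]
Here the factor $1/r$ has cancelled the square of the Strichartz constant. By the choice $r=\log N$,
\[
\ep^{2\theta}\le N^{2s\theta}y_*^\theta=e^{8s}y_*^\theta .
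\]
It follows that, for all $t\in[0,T]$,
\[
y_2(t)\le y_*(1+C\ep^2)^{r/4}\le y_*N^{C\ep^2}.
\]

Finally, $P_NU=P_NY+i\La P_N(B\re Y)$. By \eqref{tail},
\[
\norm{P_NU(t)}_2\lsm N^{1/2}y_2(t)^{1/2}+\ep N^{-9s}\lsm\ep N^{1-s+C\ep^2}.
\]
We take $C\ep^2\le1/4$ and sum over large $N$. The remaining frequencies are controlled by Proposition \ref{pert}.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}
By time reversibility it suffices to treat $t\ge0$. Take $\delta$ from Proposition \ref{pert}, and the corresponding $\delta'$ from Proposition \ref{lwp}. For small $\ep$, the solution exists on $[0,1]$ and is bounded by $\delta$ in $H^{s-10}$.

Suppose that the same holds on $[0,T]$. Proposition \ref{high} gives $\norm{U(T)}_{H^{s-2}}\le C\ep\le\delta'$, with $C$ independent of $T$. By Proposition \ref{lwp}, the solution extends to $[0,T+1]$ with the same bound $\delta$. Hence $U$ is global, and Propositions \ref{pert} and \ref{high} hold on $[0,\infty)$. They give the bounds in the theorem, and continuity in $H^{s-2}$ follows by interpolation.

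It remains to prove scattering. Since $\mathcal C\in L^1_tH^\rho$, equation \eqref{red} shows that $e^{it\La}(U-\Om(U,U))$ has a limit $U_+$ in $H^\rho$. The function $\norm{U(t)}_{2,4}$ belongs to $L^4(0,\infty)$. It is also Lipschitz, because $\pd_tU$ is bounded in $H^4$. So it tends to zero, and by Lemma \ref{nf},
\[
\norm{\Om(U,U)(t)}_2\lsm\norm{U(t)}_{2,4}^2\to0 .
\]
Thus $e^{it\La}U(t)\to U_+$ in $L^2$. As $U$ is bounded in $H^{s-3/2}$, the convergence also holds in $H^{s-2}$. \qed

\end{document}
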